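# Stability of compact hyperbolic 3-manifolds with convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact hyperbolic 3-manifold with convex boundary of genus at least two depends Hölder continuously on the induced path metric of its boundary. Nothing is assumed about the boundary beyond convexity. The exponent is absolute. The constant depends only on the number and the diameters of the boundary components, and not on the topology or the volume of the manifold. In particular, the Cohn-Vossen problem for Fuchsian manifolds has a positive answer.

## 1. Introduction

### 1.1. Stability of convex bodies in $\mathbb E^3$

By a theorem of Pogorelov [Pog], two convex bodies in Euclidean space with intrinsically isometric boundaries are congruent. Cohn-Vossen [CV] asked for a quantitative version: how different can two convex bodies be if the path metrics of their boundaries almost agree?

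**Definition 1.1.1.** A homeomorphism between metric spaces is an *$\varepsilon$-isometry* if it changes every distance by at most $\varepsilon$.

Volkov [Vol] claimed that an $\varepsilon$-isometry between the boundaries extends to a $C\varepsilon^{1/24}$-isometry between the bodies. His argument is examined in the appendix of [Pro1], which lists several steps that could not be reconstructed. Here we prove an estimate of Volkov's type for hyperbolic 3-manifolds.

### 1.2. Stability of hyperbolic 3-manifolds

All our 3-manifolds are connected and orientable. A compact hyperbolic 3-manifold $M$ has *convex boundary* if it is locally modelled on convex subsets of $\mathbb H^3$ with non-empty interior. It is then a convex subset of a unique complete hyperbolic manifold $\overline M$ with the same fundamental group. Unless $M$ is a ball or a solid torus, all its boundary components have genus at least two.

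Schlenker [Sch2] proved that a smooth strictly convex boundary determines $M$ by its induced metric. Prosanov [Pro1] removed all regularity assumptions for *Fuchsian manifolds*. These are homeomorphic to $S_g\times[0,1]$, $g\ge2$, with geodesic lower boundary and convex upper boundary $\partial^\uparrow F$. He conjectured that rigidity holds for every compact hyperbolic 3-manifold with convex boundary, and he posed the stability question, which his method does not reach even in the Fuchsian case.

**Problem 1.2.1** ([Pro1, Section 1.4]). Does an $\varepsilon$-isometry between the upper boundaries of Fuchsian manifolds $F^1,F^2$ extend to a $Cs(\varepsilon)$-isometry $F^1\to F^2$? Here $s$ should be continuous with $s(0)=0$, and $C$ should depend only on the global geometry of $\partial^\uparrow F^1$.

We prove stability for all manifolds other than the ball and the solid torus.

**Theorem A.** *Put $\alpha=1/540$. For every $D>0$ and $m\ge1$ there exist $C,\varepsilon_0>0$ with the following property. Let $M^1,M^2$ be compact hyperbolic 3-manifolds with convex boundaries. Assume that $\partial M^1$ has at most $m$ components, each of genus at least two and of diameter at most $D$. Let $f:M^1\to M^2$ be a homeomorphism that restricts to an $\varepsilon$-isometry on each boundary component, where $0<\varepsilon\le\varepsilon_0$. Then there is a diffeomorphism $G:\overline{M^1}\to\overline{M^2}$, homotopic to $f$ on $M^1$, such that*

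1. *$G$ is $(1+C\varepsilon^\alpha)$-bi-Lipschitz;*
2. *$\operatorname{dist}(G(p),f(p))\le C\varepsilon^\alpha$ for every $p\in\partial M^1$;*
3. *the symmetric difference of $G(M^1)$ and $M^2$ lies in the $C\varepsilon^\alpha$-neighbourhood of $\partial M^2$.*

The boundary may have vertices, flat pieces and bending laminations, and it may be compressible. The manifold may have arbitrarily large volume, contain arbitrarily short geodesics, or be arbitrarily thin. None of this affects the constants.

**Corollary 1.2.2.** *Problem 1.2.1 has a positive answer, with $s(\varepsilon)=\varepsilon+\varepsilon^{\alpha/2}$ and with $C$ depending only on the diameter of $\partial^\uparrow F^1$.*

Letting $\varepsilon\to0$ gives the rigidity conjectured in [Pro1] for the manifolds considered here.

**Corollary 1.2.3.** *Let $f:M^1\to M^2$ be a homeomorphism between compact hyperbolic 3-manifolds with convex boundaries of genus at least two. If $f$ restricts to an isometry of the boundaries, then $f$ is isotopic to an isometry.*

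We have not tried to optimize $\alpha$. It cannot exceed $1/2$. Indeed, the boundaries of the $r$- and $2r$-neighbourhoods of the geodesic surface in a complete Fuchsian manifold are $O(r^2)$-isometric, while the thicknesses differ by $2r$.

### 1.3. Related work

Prosanov [Pro2] proved rigidity for an open dense set of convex cone-metrics. Rigidity of non-compact convex sets in $\mathbb H^3$ is studied in [LLR, Zha].

The closest work is that of Dular and Schlenker [DS], who proved Thurston's conjecture that the convex core is determined by the metric on its boundary. They also showed that this correspondence is a $C^1$ diffeomorphism away from the Fuchsian locus. For convex cores in a compact set away from that locus, this gives a better exponent than ours. Their estimates concern boundaries of constant curvature, with constants depending on the compact set.

We use two ideas from [DS]: their integration by parts, and their use of the second derivative of the dual volume. Section 4 extends both to arbitrary variations of the boundary metric. Energy identities of this type go back to Hodgson and Kerckhoff [HK], and Brock and Bromberg [BB] used them to obtain bi-Lipschitz estimates.

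As in [Pro1], we pass from one boundary metric to the other in three stages: we simplify the first metric, move to a simplification of the second, and undo the simplification. For us the simplification is the Ricci flow, whose action on rough metrics was studied by Simon [Sim] and Richard [Ric]. We compare two Ricci flows by means of the harmonic map heat flow, following an idea of Lee and Tam [LT].

### 1.4. Further work directions

It would be interesting to find the best exponent in Theorem A, and to decide whether the dependence on $m$ is necessary. We do not treat the ball or the solid torus.

Section 2 collects the results that we quote. In Section 3 we introduce a length for paths of boundary metrics and prove Theorem A modulo the main lemmas. Section 4 contains the variation formulas, and Section 5 the proofs of the main lemmas.

## 2. Preliminaries

From now on $M$ is a compact 3-manifold whose boundary $\Sigma$ has at most $m$ components, all of genus at least two. The letters $C,c$ denote positive constants depending only on $D$ and $m$. Enlarging $D$ by a bounded amount is harmless, and we do so without comment.

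### 2.1. Convex boundaries

**Definition 2.1.1.** A smooth metric $\gamma$ on $\Sigma$ is *admissible* if its Gaussian curvature satisfies $K>-1$ and every component has diameter at most $D$.

Let $g$ be a hyperbolic metric on $M$ with smooth strictly convex boundary, inducing $\gamma$. We write $n$ for the outer normal, $B$ for the shape operator and $\mathrm{II}$ for the second fundamental form. Put
$$H=\operatorname{tr}B,\qquad \kappa=\det B=K+1,\qquad P=H\gamma-\mathrm{II}.$$
We identify symmetric forms with endomorphisms. Then $PB=\kappa\,\mathrm{id}$ and $H\ge2\sqrt\kappa$, and the Codazzi equation gives $\operatorname{div}P=0$. The universal cover is a convex set $\widetilde M\subset\mathbb H^3$ with boundary $\widetilde\Sigma$, invariant under the holonomy group $\Gamma$.

**Lemma 2.1.2.** *Suppose that $\gamma$ is admissible.*

1. *Each component of $\Sigma$ has area in $[4\pi,C]$. An intrinsic ball of radius $r\le1$ has area in $[cr^2,Cr^2]$.*
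2. *For $x\in\widetilde\Sigma$, at most $\sinh^2(R+D)$ elements $a\in\Gamma$ satisfy $\operatorname{dist}(x,ax)\le R$.*
3. *The integral of $H$ over an intrinsic ball of radius $r\le1$ is at most $Cr$. Hence $\int_\Sigma H\le C$.*

*Proof.* Part (1) follows from the Gauss–Bonnet and Bishop–Gromov theorems.

Nearest point projection onto a convex set is 1-Lipschitz. So the part of a convex surface inside a ball of radius $R$ has area at most $4\pi\sinh^2R$. A component of $\Sigma$ lifts to a measurable subset of $\widetilde\Sigma$ within distance $D$ of $x$. The translates of this subset are disjoint and have area at least $4\pi$. This gives (2).

For (3), lift the ball in the same way and push it a distance $r$ along the normals. The image lies on a convex surface, inside a ball of radius $2r$. Its area element is $\cosh^2r+H\sinh r\cosh r+\kappa\sinh^2r$. Hence $\sinh r\cosh r\int H\le4\pi\sinh^22r$. ∎

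We also use the standard smoothing of a convex boundary.

**Lemma 2.1.3.** *Let $M$ be hyperbolic with convex boundary, and let $\varepsilon>0$. There are a compact domain $N\supset M$ in $\overline M$ with smooth strictly convex boundary and a homeomorphism $M\to N$ homotopic to the inclusion. This homeomorphism moves points by less than $\varepsilon$ and is an $\varepsilon$-isometry on each boundary component.*

*Proof.* The function $\sinh\operatorname{dist}(\cdot,M)$ is strictly convex outside $M$. Approximate it by a smooth strictly convex function [GW], and let $\partial N$ be a level set close to $\partial M$. The homeomorphism slides points along a fixed smooth vector field transverse to all support planes of $M$. As $\partial N\to\partial M$, the path metrics converge uniformly, by Alexandrov's convergence theorem [Ale, Chapters III and XII]. ∎

### 2.2. Smooth realization and normalized deformations

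**Theorem 2.2.1** (Labourie [Lab], Schlenker [Sch2]). *Suppose that $M$ admits a hyperbolic metric with smooth strictly convex boundary. Then every smooth metric on $\Sigma$ with $K>-1$ is induced by such a metric, which is unique up to isotopy. A smooth path of metrics on $\Sigma$ with $K>-1$ is induced by a smooth path of hyperbolic metrics on $M$.*

The last assertion is the local inversion step of [Sch2], obtained there from the Nash–Moser theorem. An isometry of $\Sigma$ isotopic to the identity is the identity. So two hyperbolic metrics inducing the same $\gamma$ differ by a diffeomorphism that fixes $\Sigma$ pointwise.

Let $g_t$ be a smooth path of such metrics. A dot denotes the derivative in $t$.

**Lemma 2.2.2** ([Sch1]; see [DS, Lemma 1.4 and equation (10)]). *There is a unique vector field $V$ on $M$, normal along $\Sigma$, such that $h=\dot g+\mathcal L_Vg$ is traceless and divergence-free. Viewed as a $TM$-valued 1-form, $h$ satisfies*
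$$(d^\nabla)^*d^\nabla h+h=0.\tag{2.1}$$

The field $V$ solves an elliptic boundary value problem, so it depends smoothly on $t$. On $\Sigma$ we write
$$V=\zeta n,\qquad u=h(n)^\top,\qquad w=u-2\nabla\zeta.$$

### 2.3. The Ricci flow

For an admissible metric $\gamma$, let $\gamma(t)$ solve $\partial_t\gamma=-2K\gamma$ with $\gamma(0)=\gamma$, and let $d_t$ be its distance function. The condition $K>-1$ is preserved, so $\partial_t\gamma\le2\gamma$. A component with Euler characteristic $\chi$ and initial area $A$ has area $A-4\pi\chi t$.

Simon's theorem for non-collapsed manifolds with curvature bounded below [Sim] applies by Lemma 2.1.2(1). Combined with Shi's derivative estimates and the Cheeger–Gromov–Taylor bound, it gives $t_0=t_0(D)>0$ such that for $0<t\le t_0$
$$|\nabla^jK|\le C_j\,t^{-1-j/2},\qquad \operatorname{inj}\ge c\sqrt t,\qquad d_0-C\sqrt t\le d_t\le e^td_0.\tag{2.2}$$

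For a tensor $e$ we use the scale-invariant norms $\|e\|_{j,t}=\sum_{i\le j}t^{i/2}\sup|\nabla^ie|$, computed in $\gamma(t)$. Suppose that $\|e\|_{6,t}\le C$, and let $\mathcal B$ be a ball of radius $c\sqrt t$. Gagliardo–Nirenberg interpolation between $L^1$ and $C^6$ gives
$$\|e\|_{2,t}\le C\Big(t^{-1}\int_{2\mathcal B}|e|\Big)^{1/2}\quad\text{on }\tfrac32\mathcal B.\tag{2.3}$$

### 2.4. Automorphic vector fields

Let $\rho_t$ be the holonomy of $g_t$. A vector field $Z$ on $\mathbb H^3$, on the sphere at infinity $S^2$, or on an invariant subset is *automorphic* at time $t$ if
$$Z(\rho_t(a)x)=d\rho_t(a)Z(x)+\dot\rho_t(a)(x)\qquad\text{for all }a\in\pi_1M.$$
We identify Killing fields of $\mathbb H^3$ with conformal fields on $S^2$.

A continuous field $v$ on $S^2$ is *quasiconformal* if $\bar\partial v\in L^\infty$. In any visual metric, such a field differs from some conformal field by at most $C\|\bar\partial v\|_\infty$. Its *visual extension* $\operatorname{ex}(v)$ is a smooth field on $\mathbb H^3$; see [Rei] and [McM, Appendix B]. The operator $\operatorname{ex}$ is an integral operator with smooth kernel. It commutes with isometries, fixes Killing fields, and satisfies
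$$\sup|\mathcal L_{\operatorname{ex}(v)}g|\le C\|\bar\partial v\|_\infty .\tag{2.4}$$

Let $\Omega$ be the domain of discontinuity of $\Gamma$ and $\Lambda$ its limit set.

**Lemma 2.4.1.** *A locally Lipschitz automorphic field $v$ on $\Omega$ with bounded $\bar\partial v$ extends to an automorphic quasiconformal field on $S^2$, with the same value of $\|\bar\partial v\|_\infty$.*

*Proof.* By Marden's stability theorem [Mar] and the Ahlfors–Bers parametrization, $\dot\rho$ is tangent to a quasiconformal deformation. So there is an automorphic quasiconformal field $v^0$ on $S^2$.

The difference $v-v^0$ is $\Gamma$-invariant and $\Omega/\Gamma$ is compact. Bounded distortion of Möbius maps then gives $|v-v^0|=O(\operatorname{dist}(\cdot,\Lambda))$. Extend the difference by zero, and cut it off in the $r$-neighbourhood of $\Lambda$. The cut-off changes its $\bar\partial$ by a term supported in that neighbourhood and bounded independently of $r$. Since $\Lambda$ has zero area, letting $r\to0$ proves the claim. ∎

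## 3. Proof of the main theorem

### 3.1. Statements of the stability lemmas

Let $\gamma_t$ be a piecewise smooth path of admissible metrics, induced by hyperbolic metrics $g_t$. Its *energy* at time $t$ is
$$\mathcal E=\int_M\big(|h|^2+|d^\nabla h|^2\big)+\int_\Sigma\big(4H\zeta^2+P(w,w)\big).$$
With $\tau=\min_\Sigma\kappa$, its *length* is
$$L=\int\tau^{-1/4}\,\mathcal E^{1/2}\,dt.$$
The length does not depend on the parametrization. The factor $\tau^{-1/4}$ compensates for the possible thinness of the manifold.

The first lemma says that a short path has close endpoints. It is here that the constants become independent of the interior of $M$.

**Lemma 3.1.1 (Main Lemma I).** *Let $\gamma_t$, $t\in[0,1]$, have length $L\le1$. Let $\mu$ be a measure on $\Sigma$ that is bounded, for every $t$, by $C$ times the area measure of $\gamma_t$. Then there is an $e^{CL}$-bi-Lipschitz diffeomorphism $G:\overline{(M,g_0)}\to\overline{(M,g_1)}$, homotopic to the identity on $M$, such that*
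$$\int_\Sigma\operatorname{dist}(G(p),p)\,d\mu\le CL .$$

The second lemma says that smoothing is cheap, however large the initial curvature is. We combine the Ricci flow with a dilation in order to bound $\tau$ from below. The resulting path is smooth in the parameter $t^{1/6}$.

**Lemma 3.1.2 (Main Lemma II).** *For admissible $\gamma$ and $T\le t_0$, the path $(1+t^{1/6})\gamma(t)$, $0\le t\le T$, has length at most $CT^{1/12}$.*

The third lemma has two parts. Metrics with close distance functions have close smoothings, and close smoothings are joined by a short path. In both parts, $T$ is smaller than a constant depending on $D$ and $m$.

**Lemma 3.1.3 (Main Lemma IIIA).** *Let $\gamma^1,\gamma^2$ be admissible, with distance functions satisfying $|d^1-d^2|\le T^{15}$ on each component. Then there is a diffeomorphism $\varphi$ of $\Sigma$, isotopic to the identity, such that*
$$d^2(\varphi(p),p)\le C\sqrt T\ \text{ for all }p,\qquad \|\varphi^*\gamma^2(T)-\gamma^1(T)\|_{2,T}\le CT^{3/2}.$$

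**Lemma 3.1.4 (Main Lemma IIIB).** *Let $\gamma$ be admissible and $\|\gamma'-\gamma(T)\|_{2,T}\le CT^{3/2}$. Then the linear segment from $(1+T^{1/6})\gamma(T)$ to $(1+T^{1/6})\gamma'$ consists of admissible metrics and has length at most $CT^{1/2}$.*

### 3.2. Proof of Theorem A

By Lemma 2.1.3 we may assume that both boundaries are smooth and strictly convex. By [Mun] we may replace $f$ by a homotopic diffeomorphism that is uniformly close to it. These changes replace $\varepsilon$ by $4\varepsilon$ and affect conclusions (2) and (3) only through the constant.

We now identify both manifolds with $M$. Thus we have hyperbolic metrics $g^1,g^2$ inducing admissible metrics $\gamma^1,\gamma^2$, and $|d^1-d^2|\le T^{15}$, where $T=(4\varepsilon)^{1/15}$.

Take $\varphi$ from Main Lemma IIIA, and consider the path
$$\gamma^1\ \longrightarrow\ (1+T^{1/6})\gamma^1(T)\ \longrightarrow\ (1+T^{1/6})\varphi^*\gamma^2(T)\ \longrightarrow\ \varphi^*\gamma^2 .$$
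The first stage is the path of Main Lemma II, and the second is a linear segment. The third is the path of Main Lemma II for $\varphi^*\gamma^2$, run backwards. By Main Lemmas II and IIIB the total length is at most $CT^{1/12}$.

Lift this path by Theorem 2.2.1, starting at $g^1$. Extend $\varphi$ to a diffeomorphism of $M$ isotopic to the identity. By uniqueness, the lift ends at $\varphi^*g^2$, up to a diffeomorphism isotopic to the identity and fixing $\Sigma$.

Let $\mu$ be the area measure of $\gamma^1(T)$. Along the Ricci flow the area element grows by a factor of at most $e^{2T}$. Together with Main Lemma IIIA, this shows that $\mu$ satisfies the hypothesis of Main Lemma I. We obtain a $(1+CT^{1/12})$-bi-Lipschitz diffeomorphism $G:\overline{M^1}\to\overline{M^2}$, homotopic to the identity on $M$, with
$$\int_\Sigma\operatorname{dist}(G(p),\varphi(p))\,d\mu\le CT^{1/12}.$$
This proves (1).

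Put $\psi(p)=\operatorname{dist}(G(p),p)$. Since $\varphi$ moves points by at most $C\sqrt T$, we have $\int\psi\,d\mu\le CT^{1/12}$. By (2.2), for $p,q$ in one component,
$$|\psi(p)-\psi(q)|\le 2d^1(p,q)+d^2(p,q)\le 3d^1_T(p,q)+C\sqrt T.$$
Average this over the $\gamma^1(T)$-ball with centre $p$ and radius $r=T^{1/36}$. Lemma 2.1.2(1) gives
$$\psi(p)\le C\big(r+r^{-2}T^{1/12}\big)\le CT^{1/36}\le C\varepsilon^{1/540}.$$
This proves (2).

Apply Lemma 2.1.2(2) to the powers of an element of $\Gamma$. It shows that the injectivity radius of $\overline{M^2}$ along $\Sigma$ is at least $c$. Hence $G|_\Sigma$ is homotopic to the inclusion along geodesics of length at most $C\varepsilon^\alpha$. Since $H_3(\overline{M^2})=0$, the 3-chain $G(M^1)-M^2$ is carried by the track of this homotopy. This proves (3). ∎

### 3.3. Proofs of the corollaries

*Proof of Corollary 1.2.2.* A Fuchsian manifold is the union of the perpendiculars dropped from the upper boundary to the lower one. Let $z(p)$ be the length of the perpendicular from $p$. Extend the given $\varepsilon$-isometry $f$ by mapping the perpendicular from $p$ linearly onto the perpendicular from $f(p)$. The extension is a homeomorphism.

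Let $\Delta$ be the diameter of the upper boundary. Its area is at least $4\pi\cosh^2(\min z)$ and at most $2\pi(\cosh\Delta-1)$. Also $\max z\le\min z+\Delta$. So the manifold has diameter at most an absolute multiple of $1+\Delta$. This settles the case $\varepsilon\ge\varepsilon_0$.

For $0<\varepsilon\le\varepsilon_0$, double both manifolds along their lower boundaries and apply Theorem A with $m=2$. The doubles have bounded diameter, so ambient distances between boundary points change by at most $C\varepsilon^\alpha$. The distance from $p$ to its mirror image is $2z(p)$. Hence $|z^2\circ f-z^1|\le C\varepsilon^\alpha$.

If two points have heights $z,z'$ and their feet are at distance $a$, then their distance $l$ satisfies
$$\cosh l=\cosh z\cosh z'\cosh a-\sinh z\sinh z'.$$
Applied to points of the upper boundary, this shows that $\cosh a$ changes by at most $C\varepsilon^\alpha$. Applied to arbitrary points, it then shows the same for $\cosh l$. So $l$ changes by at most $C\varepsilon^{\alpha/2}$. The case $\varepsilon=0$ follows by passing to the limit. ∎

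*Proof of Corollary 1.2.3.* Apply Theorem A with $\varepsilon\to0$. By the Arzelà–Ascoli theorem, a subsequence of the maps $G$ converges to an isometry $\overline{M^1}\to\overline{M^2}$. This isometry is homotopic to $f$ and equals $f$ on $\partial M^1$, so it maps $M^1$ onto $M^2$.

The image in $\Gamma$ of each boundary group is non-elementary, and so has trivial centralizer. Hence the equivariant lifts of the two maps agree on the boundary, and the geodesic homotopy between them is constant there. Waldhausen's theorem [Wal, Theorem 7.1] turns it into an isotopy. ∎

## 4. Variation formulas

### 4.1. The energy identity

In this section $\nabla$ is the connection of $g$. The symbols $\bar\nabla$, $\operatorname{div}$ and $\operatorname{Hess}$ refer to $\gamma$. Put
$$\sigma=\dot\gamma,\qquad\theta=\operatorname{div}\sigma-d\operatorname{tr}\sigma .$$
For $x,y$ tangent to $\Sigma$, the tangential and normal parts of $d^\nabla h(n,x)$ are
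$$q(x,y)=(\nabla_nh)(x,y)-(\nabla_xh)(n,y),\qquad b(x)=(\nabla_nh)(x,n)-(\nabla_xh)(n,n).$$

**Lemma 4.1.1.** *We have $\operatorname{tr}q=0$ and*
$$q(x,y)=2\dot{\mathrm{II}}(x,y)+\langle\bar\nabla_yw,x\rangle+2\zeta\langle x,y\rangle-\sigma(x,By).\tag{4.1}$$
*Moreover,*
$$\mathcal E=\int_\Sigma\big(\langle q,\sigma\rangle-2\zeta\operatorname{tr}\sigma-\theta(w)\big).\tag{4.2}$$

*Proof.* The restriction of $h$ to $T\Sigma$ is $k=\sigma+2\zeta\,\mathrm{II}$. For tangent vectors,
$$(\nabla_xh)(y,z)=(\bar\nabla_xk)(y,z)+\mathrm{II}(x,y)u(z)+\mathrm{II}(x,z)u(y),$$
$$(\nabla_yh)(x,n)=(\bar\nabla_yu)(x)+h(n,n)\,\mathrm{II}(x,y)-k(x,By).$$

Since $h$ is traceless and divergence-free, $\operatorname{tr}q=0$. For the same reason, in an orthonormal frame $e_1,e_2$ of $T\Sigma$,
$$b(x)=\sum_i\big((\nabla_xh)(e_i,e_i)-(\nabla_{e_i}h)(e_i,x)\big).$$
Hence $b=-(\operatorname{div}k-d\operatorname{tr}k)-Pu$. The Codazzi equation gives $\operatorname{div}(\zeta\,\mathrm{II})-d(\zeta H)=-P\bar\nabla\zeta$. Therefore
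$$b=-\theta-Pw.\tag{4.3}$$

The variation $\mathrm{II}'$ of the second fundamental form under the variation $h$ of the metric satisfies
$$2\,\mathrm{II}'(x,y)=(\nabla_nh)(x,y)-(\nabla_xh)(y,n)-(\nabla_yh)(x,n)+h(n,n)\,\mathrm{II}(x,y).$$
The right-hand side equals $q(x,y)-(\bar\nabla_yu)(x)+k(x,By)$. On the other hand, $h=\dot g+\mathcal L_Vg$, and the second summand acts as the normal displacement $\zeta n$. So
$$\mathrm{II}'=\dot{\mathrm{II}}-\operatorname{Hess}\zeta+\zeta(\gamma+B^2).$$
Comparing the two expressions gives (4.1).

Differentiating the Gauss equation gives $\langle P,\dot{\mathrm{II}}\rangle=\dot K+\kappa\operatorname{tr}\sigma$. The variation of the curvature is $2\dot K=\operatorname{div}\theta-K\operatorname{tr}\sigma$. Pair (4.1) with $P$, and use $\operatorname{tr}q=0$ and $\kappa-K=1$. We obtain
$$-\langle q,\mathrm{II}\rangle=\langle q,P\rangle=\operatorname{div}(\theta+Pw)+\operatorname{tr}\sigma+2H\zeta.\tag{4.4}$$

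Finally, (2.1) and Stokes' theorem give
$$\int_M\big(|h|^2+|d^\nabla h|^2\big)=\int_\Sigma\big(\langle q,k\rangle+b(u)\big).$$
Substitute $k=\sigma+2\zeta\,\mathrm{II}$ and $u=w+2\bar\nabla\zeta$, and use (4.3) and (4.4). The terms
$$-2\zeta\operatorname{div}(\theta+Pw)\quad\text{and}\quad-2\langle\theta+Pw,\bar\nabla\zeta\rangle$$
cancel after integration. What remains is (4.2). ∎

### 4.2. Conformal and linear paths

In both corollaries we use $P^{-1}=B/\kappa\le(H/\kappa)\,\mathrm{id}$.

**Corollary 4.2.1.** *If $\dot\gamma=2\psi\gamma$, then*
$$\mathcal E\le\int_\Sigma\Big(\frac{16\psi^2}{H}+\frac{4H|d\psi|^2}{\kappa}\Big).$$

*Proof.* Here $\langle q,\sigma\rangle=0$, $\operatorname{tr}\sigma=4\psi$ and $\theta=-2d\psi$. So $\mathcal E=\int(-8\zeta\psi+2\,d\psi(w))$. Apply the Cauchy–Schwarz inequality, using $\int(4H\zeta^2+P(w,w))\le\mathcal E$. ∎

**Corollary 4.2.2.** *Let $\gamma_t=\gamma_0+t\sigma$, $t\in[0,1]$, be admissible metrics with $\kappa\ge\tau_0$, $|\sigma|\le s_0\le1$ and $|\bar\nabla\sigma|\le s_1$. Then*
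$$\int_0^1\mathcal E\,dt\le C\big(s_0+\tau_0^{-1/2}s_0^2+\tau_0^{-1}s_1^2\big).$$

*Proof.* Put $\hat\sigma=\sigma-(\operatorname{tr}\sigma)\gamma$ and $Y(t)=\int_\Sigma\langle\mathrm{II},\hat\sigma\rangle$. Then
$$\langle q,\sigma\rangle=\langle q,\hat\sigma\rangle,\qquad\operatorname{div}\hat\sigma=\theta,\qquad\operatorname{tr}\hat\sigma=-\operatorname{tr}\sigma.$$
Since $\sigma$ is independent of $t$ and $|\mathrm{II}|\le H$, we have $\dot Y=\int\langle\dot{\mathrm{II}},\hat\sigma\rangle+O(\int H|\sigma|^2)$. Substituting (4.1) in (4.2) gives
$$\mathcal E=2\dot Y-\int_\Sigma\big(4\zeta\operatorname{tr}\sigma+2\theta(w)\big)+O\Big(\int_\Sigma H|\sigma|^2\Big).$$
The Cauchy–Schwarz inequality yields
$$\tfrac12\mathcal E\le2\dot Y+C\int_\Sigma\Big(H|\sigma|^2+\frac{|\sigma|^2}H+\frac{H|\bar\nabla\sigma|^2}\kappa\Big).$$
Integrate in $t$. By Lemma 2.1.2(3), $\int H\le C$ and $|Y|\le Cs_0$. ∎

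## 5. Stability lemmas

### 5.1. Proof of Main Lemma I

Choose developing maps of $g_t$ that depend smoothly on $t$, and let $X_t$ be their restrictions to the boundary. Fix $t$ and put $\nu=\tau^{-1/4}\mathcal E^{1/2}$.

Add the lift of $V$ to the derivative of the developing map. This gives an automorphic field $W$ on $\widetilde M\subset\mathbb H^3$ with
$$\mathcal L_Wg=h,\qquad W=\dot X+\zeta n\ \text{ on }\widetilde\Sigma.$$
Since $H\ge2\sqrt\tau$,
$$\int_\Sigma|\zeta|\le\Big(\int_\Sigma H\zeta^2\Big)^{1/2}\Big(\int_\Sigma H^{-1}\Big)^{1/2}\le C\nu.\tag{5.1}$$

The field $W$ is controlled only in an integral sense. We will replace it by a field on all of $\mathbb H^3$ with uniformly small strain.

For $x\in\widetilde M$, let $\mathbf k(x)$ be the Killing field that has at $x$ the same value as $W$ and the same skew part of the covariant derivative. Measure Killing fields by their 1-jets at $x$. Then
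$$|d\mathbf k|\le C\big(|h|+|d^\nabla h|\big).\tag{5.2}$$
To see this at $x$, subtract $\mathbf k(x)$ from $W$, which does not change $h$. Now $W(x)=0$ and $\nabla W=h/2$ at $x$. By the Ricci identity, the derivative at $x$ of the skew part of $\nabla W$ is $d^\nabla h/2$, up to the order of the arguments.

Fix $x_0\in\widetilde\Sigma$, and let $Q$ be the intersection of $\widetilde M$ with the ball of radius $D+3$ about $x_0$. On this ball the hyperbolic metric is comparable to the Euclidean metric of the Klein model centred at $x_0$. The two Gauss–Kronecker curvatures of a surface are comparable too. So are the norms on Killing fields taken at different points of the ball.

**Claim 1.** $\operatorname{vol}Q\ge c\sqrt\tau$.

In the Klein model, $\partial Q$ contains a smooth piece of area at least $c$ on which the Euclidean curvature $K_E$ is at least $c\tau$. The integral $\int K_E^{1/4}$ is invariant under volume-preserving affine maps. By John's theorem, one such map puts $Q$ into a ball of radius $C(\operatorname{vol}Q)^{1/3}$. Hölder's inequality then gives $\int K_E^{1/4}\le C(\operatorname{vol}Q)^{1/2}$. The claim follows.

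**Claim 2.** There is a Killing field $\mathbf k_0$ such that $\int_{\widetilde\Sigma\cap Q}|\mathbf k-\mathbf k_0|\le C\nu$.

By John's theorem, $Q$ is the image of a convex body $Q_0$ under an affine map with linear part of norm at most 1, where $Q_0$ lies between concentric balls of radii 1 and 3. The $L^1$ Poincaré and trace inequalities hold on $Q_0$ with absolute constants. The affine map increases neither boundary area nor the size of differentials pulled back to $Q_0$. So if $\mathbf k_0$ is the Euclidean mean of $\mathbf k$ over $Q$, then
$$\int_{\partial Q}|\mathbf k-\mathbf k_0|\le\frac C{\operatorname{vol}Q}\int_Q|d\mathbf k|\le\frac C{(\operatorname{vol}Q)^{1/2}}\Big(\int_Q\big(|h|^2+|d^\nabla h|^2\big)\Big)^{1/2}.$$
By Lemma 2.1.2(2), the projection $Q\to M$ has multiplicity at most $C$. Claim 2 now follows from Claim 1.

**Claim 3.** There is a smooth automorphic field $Z$ on $\mathbb H^3$ such that
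$$\sup|\mathcal L_Zg|\le C\nu,\qquad\int_\Sigma|\dot X-Z|\le C\nu .$$

For $p\in\widetilde\Sigma$, let $\bar{\mathbf k}(p)$ be the average of $\mathbf k$ over the component containing $p$, with weight $\max\{0,1-d(p,\cdot)\}$. Here $d$ is the intrinsic distance. The total weight is at least $c$. By Claim 2,
$$|\bar{\mathbf k}-\mathbf k_0|+|d\bar{\mathbf k}|\le C\nu\tag{5.3}$$
almost everywhere on the intrinsic unit ball about $x_0$.

The hyperbolic Gauss map sends $p$ to the endpoint of the outer normal ray. It is an equivariant diffeomorphism $\widetilde\Sigma\to\Omega$. In the visual metric from $p$, its differential at $p$ is $\mathrm{id}+B\ge\mathrm{id}$. Let $\pi$ be its inverse, and define
$$v(\xi)=\bar{\mathbf k}(\pi(\xi))(\xi),\qquad \xi\in\Omega .$$
This field is automorphic, because averaging commutes with the affine action of $\pi_1M$ on Killing fields.

Killing fields are holomorphic on $S^2$, so only the variation of $\bar{\mathbf k}\circ\pi$ contributes to $\bar\partial v$. The norm $|\bar\partial v|$ is conformally invariant, and $x_0$ is arbitrary. Therefore (5.3) gives $|\bar\partial v|\le C\nu$ almost everywhere on $\Omega$. Extend $v$ by Lemma 2.4.1 and put $Z=\operatorname{ex}(v)$. This field is automorphic, and the first estimate follows from (2.4).

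For the second estimate, work in the visual metric from $x_0$. The field $v$ is uniformly $C\nu$-close to some conformal field. By (5.3) it is also $C\nu$-close to $\mathbf k_0$ on the Gauss image of the unit ball about $x_0$, and this image has area at least $c$. A conformal field that is at most $C\nu$ on a set of area $c$ is at most $C\nu$ everywhere, after enlarging $C$. So $|v-\mathbf k_0|\le C\nu$ on $S^2$, and hence $|Z-\mathbf k_0|\le C\nu$ on $Q$.

Since $W(x)=\mathbf k(x)(x)$, Claim 2 gives $\int_{\widetilde\Sigma\cap Q}|W-Z|\le C\nu$. The field $W-Z$ is invariant, and $\widetilde\Sigma\cap Q$ covers a whole component of $\Sigma$. Summing over the components and using (5.1), we get Claim 3.

It remains to integrate in $t$. On each smooth piece of the path, the construction of $Z=Z_t$ involves no choices and is continuous in $t$, together with all spatial derivatives. Bounded strain implies that the radial component of $Z_t$ grows at most linearly. So $Z_t$ generates a flow $\widetilde G_t$ of $\mathbb H^3$.

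By Claim 3, $\widetilde G_t$ is $e^{CL}$-bi-Lipschitz. Automorphy and uniqueness for ordinary differential equations give
$$\widetilde G_t\circ\rho_0(a)=\rho_t(a)\circ\widetilde G_t.$$
So $\widetilde G_1$ descends to a diffeomorphism $G$ in the required homotopy class. The curve $t\mapsto\widetilde G_t^{-1}X_t(p)$ has speed at most $e^{CL}|\dot X_t-Z_t|$. Hence
$$\operatorname{dist}(G(p),p)\le C\int_0^1|\dot X_t-Z_t|(p)\,dt .$$
Integrating with respect to $\mu$ and applying Claim 3 finishes the proof. ∎

### 5.2. Proof of Main Lemma II

Let $K$ be the curvature of $\gamma(t)$, and put $\kappa_0=K+1$ and $\lambda^2=1+t^{1/6}$. The path $\lambda^2\gamma(t)$ is conformal, with
$$\psi=\dot\lambda/\lambda-K,\qquad \kappa=(\kappa_0+t^{1/6})/\lambda^2 .$$
In particular $\tau\ge t^{1/6}/2$. By Gauss–Bonnet $\int\kappa_0\le C$, and by (2.2) $\kappa_0\le C/t$. We estimate the two terms of Corollary 4.2.1.

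For the first term, $\psi^2\le C(t^{-5/3}+\kappa_0^2)$ and $H\ge2\sqrt\kappa$. So
$$\int\frac{\psi^2}H\le Ct^{-5/3-1/12}+C\int\kappa_0^{3/2}\le Ct^{-7/4}.$$

For the second term, cover $\Sigma$ by balls $\mathcal B_j$ of radius $c\sqrt t$ such that the balls $2\mathcal B_j$ have bounded overlap. Put
$$m_j=\int_{2\mathcal B_j}\kappa_0,\qquad H_j=\int_{\mathcal B_j}H.$$
Then $\sum m_j\le C$. Lemma 2.1.2(3) gives $\sum H_j\le C$ and $H_j\le C\sqrt t$.

By (2.2) and (2.3), $\|t\kappa_0\|_{2,t}\le Cm_j^{1/2}$ on $\frac32\mathcal B_j$. A non-negative function $e$ on a disc of unit size satisfies $|de|^2\le Ce\|e\|_{C^2}$ on a smaller concentric disc. After rescaling, this gives
$$\frac{|d\kappa_0|^2}{\kappa_0}\le Ct^{-2}m_j^{1/2}\quad\text{on }\mathcal B_j .$$
Therefore
$$\int\frac{H|d\psi|^2}\kappa\le Ct^{-2}\sum H_jm_j^{1/2}\le Ct^{-2}\Big(\sum H_j\Big)^{1/2}\Big(\sum H_jm_j\Big)^{1/2}\le Ct^{-7/4}.$$

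Thus $\tau^{-1/4}\mathcal E^{1/2}\le Ct^{-1/24-7/8}=Ct^{-11/12}$. The integral of this bound over $[0,T]$ is $CT^{1/12}$. ∎

### 5.3. Proof of Main Lemma IIIA

We treat each component separately, so assume that $\Sigma$ is connected. Put
$$\delta=T^5,\qquad\eta=T^4,$$
so that $|d^1-d^2|\le\delta^3$. The plan is to construct a contracting map between the two surfaces, and to show that it remains contracting when everything evolves. The areas almost agree, so the map must then be almost isometric.

#### 5.3.1. An almost contracting map

Let $N=(\Sigma,\gamma^2(\delta))$. We construct a smooth map $\varphi_0:(\Sigma,\gamma^1)\to N$ such that
$$|d\varphi_0|\le1+C_0\delta,\qquad d_N(\varphi_0(p),p)\le C\delta^2,\tag{5.4}$$
where $|\cdot|$ is the operator norm.

We embed $N$ in a Hilbert space by distance functions, as in [Fuk]. Rescale lengths in $N$ by $\delta^{-1}$. By (2.2), the resulting metric is Euclidean up to $O(\delta)$ in $C^4$, in normal coordinates on balls of radius 10. Fix a smooth non-increasing function $\omega\ge0$ that is positive at $0$ and vanishes on $[1,\infty)$. Define
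$$\iota:N\to L^2(N),\qquad\iota(x)=\omega\big(d_N(x,\cdot)^2/\delta^2\big).$$
Normalize $\omega$ so that the same formula gives an isometric immersion of the Euclidean plane. Comparison with the plane shows that
$$\iota^*\langle\cdot,\cdot\rangle=(1+O(\delta))\gamma^2(\delta),\qquad|\nabla d\iota|\le C/\delta,\qquad|\iota(x)-\iota(y)|\ge c\min\{d_N(x,y),\delta\}.$$
So the nearest point projection $\Pi$ to $\iota(N)$ is smooth on the $c\delta$-neighbourhood of $\iota(N)$. At distance $O(\delta^2)$ from $\iota(N)$, the differential of $\iota^{-1}\Pi$ has norm at most $1+C\delta$.

Let $e$ be a unit vector of $L^2(N)$, and put $y=\langle\iota,e\rangle$. With $\ell=1+C\delta$ we have
$$|y(p)-y(p')|\le\ell\,\big(d^1(p,p')+\delta^3\big).$$
Hence $y$ is within $2\delta^3$ of the function $\inf_{p'}\big(y(p')+\ell\,d^1(\cdot,p')\big)$, which is $\ell$-Lipschitz for $d^1$.

Let $\mathsf P_s$ be the heat semigroup of $\gamma^1$. Since $K\ge-1$, for $s\le1$ every function $j$ satisfies the standard estimates [BGL]
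$$|d\mathsf P_sj|\le e^s\operatorname{Lip}j,\qquad|d\mathsf P_sj|\le Cs^{-1/2}\sup|j|,\qquad|\mathsf P_sj-j|\le C\sqrt s\operatorname{Lip}j .$$
Take $s=\delta^4$, and apply these to the Lipschitz part of $y$ and to the remainder. We get $|d\mathsf P_sy|\le1+C\delta$ and $|\mathsf P_sy-y|\le C\delta^2$. This holds for every $e$, so $\varphi_0=\iota^{-1}\Pi\,\mathsf P_s\iota$ satisfies (5.4).

The injectivity radius of $N$ is much larger than $\delta^2$. So $\varphi_0$ is homotopic to the identity and has degree one. Let $A^i$ be the area of $\gamma^i$. Then (5.4) gives $A^2\le A^1+C\delta$. Exchanging the two metrics, we conclude that
$$|A^1-A^2|\le C\delta.\tag{5.5}$$

#### 5.3.2. The map remains contracting

Put $\beta=(1-\eta)(1+C_0\delta)^{-2}$ and $\tilde\gamma(t)=\beta\,\gamma^2(\delta+t/\beta)$. This is a Ricci flow with curvature $\tilde K\ge-2$. Write $\gamma=\gamma^1(t)$.

Let $\varphi_t:(\Sigma,\gamma^1(t))\to(\Sigma,\tilde\gamma(t))$ be the harmonic map heat flow starting at $\varphi_0$. It exists as long as $d\varphi_t$ stays bounded. Put $S=\varphi_t^*\tilde\gamma(t)$, and let $J$ be the signed Jacobian of $\varphi_t$. Initially $S\le(1-\eta)\gamma$.

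The areas of the two flows grow at the same rate, and $\varphi_t$ has degree one. So (5.5) gives
$$\int(1-J)=\eta A^1+O(\delta)\tag{5.6}$$
at all times.

We claim that $S\le\gamma$ on $[0,T]$. Work on the maximal subinterval starting at $0$ on which this holds. In dimension two the Bochner formula reads
$$(\partial_t-\Delta)S=-2KS-2\tilde K\,(S-J^2\gamma)-2\sum_i\big\langle\nabla d\varphi(e_i,\cdot),\nabla d\varphi(e_i,\cdot)\big\rangle .$$
Both eigenvalues of $S$ lie in $[J^2,1]$. Hence
$$0\le S-J^2\gamma\le2(1-J)\gamma,\qquad0\le\gamma-S\le2(1-J)\gamma.\tag{5.7}$$
Thus $(\partial_t-\Delta)S\le-2KS+8(1-J)\gamma$.

Let $\Phi\ge0$ solve $(\partial_t-\Delta)\Phi=8(1-J)$ with $\Phi(0)=0$. The tensor $U=(1-\eta+\Phi)\gamma-S$ satisfies $(\partial_t-\Delta)U\ge-2KU$. The maximum principle gives
$$S\le(1-\eta+\Phi)\gamma .\tag{5.8}$$

We now show that $\Phi$ is much smaller than $\eta$. By (5.6), $\int\Phi\le C\eta T$. By (5.8), the function
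$$\Theta=1-\eta+\Phi-J$$
is non-negative. The area of $\gamma$ is $A^1+O(T)$, so (5.6) gives
$$\int\Theta\le C(\delta+\eta T)\le CT^5 .$$
Also $1-J\le\eta+\min\{2,\Theta\}$. So the source of $\Phi$ is a constant of order $\eta$, plus a bounded term whose integral is much smaller than $\eta$.

Consider a non-negative solution of the heat equation on the evolving surface, started at time $t'$. Its supremum does not increase, and its integral grows by a bounded factor. By (2.2), the geometry on $[t/2,t]$ is bounded at scale $\sqrt t$. The local parabolic mean value inequality therefore bounds its supremum at time $t$ by $C/(t-t')$ times its initial integral. Duhamel's formula now gives
$$\Phi\le8\eta T+8\int_0^t\min\Big\{2,\frac{CT^5}{t-t'}\Big\}\,dt'\le CT^5\log\frac1T<\frac\eta2$$
for small $T$. By (5.8), $S\le(1-\eta/2)\gamma$. So the maximal subinterval is all of $[0,T]$, and the claim is proved.

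#### 5.3.3. The map is almost isometric

We have $|d\varphi_t|\le1$, and both flows satisfy the curvature bounds in (2.2). The usual Bernstein–Shi estimates (compare [LT]) therefore give
$$|\nabla^jd\varphi_t|\le C_jt^{-j/2}.$$
Put $\varphi=\varphi_T$ and $e=\gamma^1(T)-\varphi^*\tilde\gamma(T)$. Then $\|e\|_{6,T}\le C$. By (5.6) and (5.7), $\int|e|\le C\eta$. So (2.3) yields
$$\|e\|_{2,T}\le C(\eta/T)^{1/2}=CT^{3/2}.$$

In particular, $\varphi$ is a local diffeomorphism. It is homotopic to the identity, so it is a diffeomorphism isotopic to the identity.

By (2.2), the metrics $\tilde\gamma(T)$ and $\gamma^2(T)$ differ by at most $C(\eta+\delta/T)\le CT^4$ in the norm $\|\cdot\|_{2,T}$. Together with the bounds on the derivatives of $\varphi$, this gives the required estimate for $\varphi^*\gamma^2(T)-\gamma^1(T)$.

Finally, $|\partial_t\varphi_t|\le Ct^{-1/2}$ in the metric $\tilde\gamma(t)$, and $\tilde\gamma(T)\le C\tilde\gamma(t)$. With (5.4), this shows that $\varphi$ moves points by at most $C\sqrt T$ in $\tilde\gamma(T)$. By the distance estimate in (2.2), the same bound holds in $\gamma^2$. ∎

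### 5.4. Proof of Main Lemma IIIB

The difference $\gamma'-\gamma(T)$ and its first two derivatives are bounded by $CT^{3/2}$, $CT$ and $CT^{1/2}$ respectively. The curvature of $\gamma(T)$ is at most $C/T$ in absolute value. So every metric on the segment from $\gamma(T)$ to $\gamma'$ has curvature at least $-1-CT^{1/2}$.

After multiplication by $1+T^{1/6}$, these metrics satisfy $\kappa\ge T^{1/6}/4$ for small $T$. In particular they are admissible. Apply Corollary 4.2.2 with
$$\tau_0=T^{1/6}/4,\qquad s_0=CT^{3/2},\qquad s_1=CT.$$
It gives $\int_0^1\mathcal E\,dt\le CT^{3/2}$. By the Cauchy–Schwarz inequality, the length is at most $CT^{3/4-1/24}\le CT^{1/2}$. ∎
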